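\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Static avalanches in the SK model]{Static avalanches in the\\ Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spin glasses, ground states, avalanches, Parisi measure}
\subjclass[2020]{Primary: 60K35, 82B44}

\begin{document}

\begin{abstract}
The ground-state magnetization of the Sherrington--Kirkpatrick model is a step function of the applied field. Le Doussal, M\"uller and Wiese computed the density of its steps with the replica method. We prove their zero-field formula for the unperturbed model in a uniform field that is swept over a long interval on the scale $N^{-1/2}$. The result gives the joint density of the size of a step and of the overlap between the two ground states involved. It shows that the whole response is carried by rearrangements of a positive fraction of the spins, and that the step sizes follow a power law with exponent $\tau=1$. The proof combines Gaussian integration by parts at zero temperature with log-concavity of the disorder conditioned on the competing states.
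\end{abstract}

\maketitle

\section{Introduction and main results}

The Sherrington--Kirkpatrick (SK) model in a uniform magnetic field $h=x/\sqrt N\ge0$ has the Hamiltonian
\begin{equation}
H_x(\sigma)=H(\sigma)+x\,m(\sigma),\qquad \sigma\in\Sigma_N:=\{-1,1\}^N,
\end{equation}
where
$$
H(\sigma):=\frac12\,\sigma\cdot G\sigma,\qquad m(\sigma):=\frac1{\sqrt N}\sum_{i=1}^N\sigma_i .
$$
The matrix $G$ is symmetric. Its entries $G_{ij}$, $i\le j$, are independent centered Gaussians of variance $(1+\delta_{ij})/N$. The overlap of two configurations is $R(\sigma,\sigma'):=\sigma\cdot\sigma'/N$.

Since $H$ is even, it is enough to maximize $H_x$ over a fixed set $\Sigma_N^+\subset\{m\ge0\}$ that contains exactly one of $\sigma,-\sigma$ for every $\sigma$. Any three of the matrices $\sigma\sigma^T$, $\sigma\in\Sigma_N^+$, are affinely independent, so almost surely no three of the lines $x\mapsto H_x(\sigma)$ meet. The ground state is therefore unique in $\Sigma_N^+$ except at finitely many fields $0<x_1<x_2<\cdots$. At $x_j$ it jumps from a configuration $\sigma^-$ to a configuration $\sigma^+$. This is called a {\it static avalanche}. Its size and its overlap are
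$$
\Delta_j:=m(\sigma^+)-m(\sigma^-)>0,\qquad Q_j:=R(\sigma^-,\sigma^+).
$$

These steps were seen numerically by Young and Kirkpatrick \cite{YK}. They are of interest for two reasons. They show replica symmetry breaking in the magnetization curve of a single sample. They also depend on energy differences of order one at zero temperature, whereas the Parisi formula describes energies of order $N$.

The answer is expressed through the zero-temperature order parameter. For a nonnegative, nondecreasing, right-continuous and integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
$$
\partial_t\Phi+\tfrac12\big(\Phi_{yy}+\gamma(t)\Phi_y^2\big)=0,\qquad \Phi(1,y)=|y| .
$$
Auffinger and Chen \cite{AC2} proved that
\begin{equation}\label{eq:parisi}
e_0:=\lim_{N\to\infty}\frac1N\E\max_\sigma H(\sigma)=\min_\gamma\Big\{\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt\Big\}.
\end{equation}
The minimizer is unique \cite{CHL}, and from now on $\gamma$ denotes it. Building on the positive-temperature work of Lopatto \cite{Lop}, H.-B. Chen \cite[Theorem 1.3]{Chen} showed that $\gamma$ is continuous and strictly increasing, with $\gamma(0)=0$. Define a measure on $[0,1)\times(0,\infty)$ and its marginal density by
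\begin{equation}\label{eq:rho}
\rho(dq,ds):=\frac{s\,e^{-s^2/(4(1-q))}}{\sqrt{4\pi(1-q)}}\,d\gamma(q)\,ds,
\qquad
\rho(s):=\int_0^1\frac{s\,e^{-s^2/(4(1-q))}}{\sqrt{4\pi(1-q)}}\,d\gamma(q).
\end{equation}
Our main result says that $\rho$ is the density of avalanches per unit of $x$.

\begin{thm}\label{thm:main}
For every bounded continuous function $\phi$ on $[-1,1]\times[0,\infty)$,
$$
\lim_{L\to\infty}\ \limsup_{N\to\infty}\ \Big|\frac1L\,\E\sum_{x_j\le L}\Delta_j\,\phi(Q_j,\Delta_j)-\int s\,\phi(q,s)\,\rho(dq,ds)\Big|=0 .
$$
\end{thm}

\begin{rem}
The measure $s\rho(dq,ds)$ has total mass one, by Lemma \ref{lem:parisi}. Thus the susceptibility equals one, and avalanches that flip $o(N)$ spins contribute nothing to it.
\end{rem}

Formula \eqref{eq:rho} was predicted by Le Doussal, M\"uller and Wiese \cite{LMW1}, \cite[Eq. (57)]{LMW2}. Stepwise responses of models with one step of replica symmetry breaking had been studied, also with replicas, by Yoshino and Rizzo \cite{YR}. We know of no earlier rigorous result on the law of the steps in the SK model. The closest work is that of Aronow and Lopatto \cite{AL}, who identified the limiting overlap array at every fixed positive temperature and field; for generic mixed models this is due to Panchenko \cite{Pan}. These results let $N\to\infty$ at fixed temperature, so they do not locate the exact ground state or its crossings. At zero temperature, it was known that every overlap in the support of $d\gamma$ is approximately realized by states within $\eps N$ of the maximum \cite{ACZ}.

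The second result gives the avalanche exponent, defined by $\rho(s)=s^{-\tau+o(1)}$ as $s\to0$. It confirms the value $\tau=1$ found in \cite{LMW1,LMW2}.

\begin{thm}\label{thm:tau}
There are constants $c,C>0$ such that, for $0<s\le1/2$,
$$
\frac{c}{s\,(\log(1/s))^{3/2}}\le\rho(s)\le\frac{C\,(\log(1/s))^{1/2}}{s}.
$$
\end{thm}

Theorem \ref{thm:main} also counts the avalanches.

\begin{cor}\label{cor:count}
Let $s_0>0$ and $0<q_0<1$. In the double limit of Theorem \ref{thm:main},
\begin{align*}
\frac1L\,\E\,\#\{j:x_j\le L,\ \Delta_j\ge s_0\}&\to\int_{s_0}^\infty\rho(s)\,ds,\\
\frac1L\,\E\,\#\{j:x_j\le L,\ |Q_j|\le q_0\}&\to\int_0^{q_0}\sqrt{\frac{1-q}{\pi}}\,d\gamma(q).
\end{align*}
\end{cor}

The limit $L\to\infty$ serves to break the symmetry $\sigma\mapsto-\sigma$. Two further predictions of \cite{LMW2} are not addressed here: a version of \eqref{eq:rho} around a fixed nonzero field, and the convergence of $s\rho(s)$ to a constant as $s\to0$.

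Formula \eqref{eq:rho} has a simple interpretation \cite[Section IV.C]{LMW2}. States tied with the ground state should occur with density $d\gamma(q)$ at overlap $q$, and the difference of the two magnetizations should be Gaussian with variance $2(1-q)$. In Section \ref{sec:ties} we prove the first assertion for the absolute overlap. We apply the divergence theorem on the polyhedron of matrices $G$ for which a given $\sigma$ is the ground state. The boundary terms can be evaluated because $\sigma\cdot G^k\sigma'/N$ is close to an explicit function of the overlap for {\it all} pairs of near-ground states.

The second assertion is delicate, because the field selects the competing states according to their magnetization. In Section \ref{sec:main} we condition on the two states and regard the field as a vector of random signs. Log-concavity shows that the difference of the magnetizations is stochastically smaller in absolute value than the Gaussian. A lower bound on the susceptibility then forces equality. The sign of the overlap is settled by the bound $\|G\|\le2+o(1)$.

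The fact that Gaussian disorder conditioned on replicas is strongly log-concave has been used in several recent works, see \cite{BM,CHI,Dyson}. Lemma \ref{lem:conc} is a version of this idea.

We write $(v,w):=v\cdot w/N$ and $|v|^2:=(v,v)$ for vectors in $\R^N$, and $\|G\|$ for the operator norm. The vector $\one_S$ is the indicator of $S\subset\{1,\dots,N\}$, $\one$ is the vector of ones, and products of vectors are taken coordinatewise. An event has {\it overwhelming probability} if it fails with probability at most $e^{-cN}$ for some $c>0$ and all large $N$. The binary entropy function is denoted by $J$. Terms $o(1)$ vanish as $N\to\infty$ with the other parameters fixed.

\section{Near-ground states and the density of ties}\label{sec:ties}

We start with two identities for the order parameter. Put $\chi(t):=\int_t^1\gamma$. For a Brownian motion $W$, let
$$
dX_t=\gamma(t)\Phi_y(t,X_t)\,dt+dW_t,\quad X_0=0,\qquad M_t:=\Phi_y(t,X_t),\quad A_t:=\Phi_{yy}(t,X_t).
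$$
We use the following facts from \cite{CHL} and \cite[Section 3.1]{Chen}. The function $\Phi(t,\cdot)$ is convex and $1$-Lipschitz, and it tends to $|\cdot|$ as $t\to1$. Its derivatives in $y$ of positive order are bounded and continuous on $[0,T]\times\R$ for $T<1$. Finally, $\E M_t^2=t$ on the support of $d\gamma$, which is all of $[0,1)$.

\begin{lem}\label{lem:parisi}
We have $\chi(0)=1$ and $e_0=\int_0^1\chi=\int_0^1t\gamma(t)\,dt$. Moreover $\E A_t=\chi(t)$, and $\chi(1-a)\le C\sqrt{a\log(e/a)}$ for $0<a\le1$.
\end{lem}

\begin{proof}
It\^o's formula gives $dM_t=A_t\,dW_t$ and $d\,\E A_t=-\gamma(t)\E A_t^2\,dt$. Hence $\E A_t^2=1$, $A_0=1$ and $\E A_t=1-\int_0^t\gamma$. The martingale $M$ has a limit $M_1\in\{-1,1\}$, and $M_1X_1=|X_1|$ by convexity. For $t=1-a$,
\begin{equation}\label{eq:cov}
\int_t^1\E A_v\,dv=\E\big[(M_1-M_t)(W_1-W_t)\big].
\end{equation}
Here $|M_1-M_t|\le2$ and $\E|M_1-M_t|=\E(1-M_t^2)=a$. Splitting according to whether $|W_1-W_t|^2$ exceeds $2a\log(e/a)$, we bound \eqref{eq:cov} by $Ca^{3/2}\sqrt{\log(e/a)}$. Since $\E A_v$ is nonnegative and decreasing, it follows that $\E A_{1-a}\le C\sqrt{a\log(e/a)}$. In particular $\E A_t\to0$ as $t\to1$. This gives $\chi(0)=1$ and $\E A_t=\chi(t)$.

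It\^o's formula for $\Phi(t,X_t)$ and for $M_tX_t$ gives
$$
\Phi(0,0)+\frac12\int_0^1t\gamma(t)\,dt=\E|X_1|=\int_0^1\big(\chi(t)+t\gamma(t)\big)\,dt .
$$
By \eqref{eq:parisi}, $e_0=\int_0^1\chi$.
\end{proof}

Let $U_k$ be the Chebyshev polynomials defined by $\sum_{k\ge0}U_k(\lambda)z^k=(1-\lambda z+z^2)^{-1}$, with $U_{-1}=0$. They are orthogonal for the semicircle law. Thus, for fixed $\delta>0$ and $i\ge1$, with overwhelming probability \cite{AGZ},
\begin{equation}\label{eq:goe}
\|G\|\le2+\delta,\qquad |\tr U_i(G)|\le\delta N .
\end{equation}
Define odd functions $\kappa_k$ on $[-1,1]$ by
\begin{equation}\label{eq:kappa}
\kappa_k(q):=(k+1)\int_0^q\chi(t)^k\,dt,\qquad q\ge0 .
\end{equation}
Since $\gamma\kappa_k'=-(\chi^{k+1})'$, two integrations by parts give
\begin{equation}\label{eq:algebra}
\int_0^1\big(\kappa_j(1)\kappa_k(1)-\kappa_j\kappa_k\big)\,d\gamma
=\int_0^1\big(\chi^{j+1}\kappa_k'+\chi^{k+1}\kappa_j'\big)\,dt=\kappa_{j+k+1}(1).
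\end{equation}
This holds for any nonnegative, nondecreasing, integrable function in place of $\gamma$.

We also need Gaussian calculus on symmetric matrices, with the Hilbert--Schmidt inner product. The density of $G$ is proportional to $e^{-N\tr G^2/4}$. For a polynomial vector field $V=V(G)$, put
$$
\cL V:=\frac N2\tr(GV)-\operatorname{div}V .
$$
Then $\E[f\cL V]=\E[\partial_Vf]$ and $\cL(fV)=f\cL V-\partial_Vf$. For vectors $v,w$, let $v\odot w:=(vw^T+wv^T)/N^2$, so that
$$
\partial_{v\odot w}H(\sigma)=(v,\sigma)(w,\sigma),\qquad \cL(v\odot w)=(v,Gw)-\operatorname{div}(v\odot w).
$$
A term $BEw'$ in the derivative of $w$ in the direction $E$ contributes $N^{-1}\big((v,w')\tr B+(Bv,w')\big)$ to the divergence. We have $\partial_EU_k(G)=\sum_{i<k}U_i(G)EU_{k-1-i}(G)$, as well as $\lambda U_k-U_{k-1}=U_{k+1}$ and $U_jU_{k+1}-U_{j-1}U_k=U_{j+k+1}$. For $\sigma,\sigma'\in\Sigma_N$ these rules give
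\begin{equation}\label{eq:L}
\cL\big(U_j(G)\sigma\odot U_k(G)\sigma'\big)=\big(\sigma,U_{j+k+1}(G)\sigma'\big)+\text{error}.
\end{equation}
The error is at most $CN^{-1}(1+\|G\|)^C\big(1+\sum_{1\le i\le j+k}|\tr U_i(G)|\big)$, which is negligible by \eqref{eq:goe}.

The functions $\kappa_k$ will be identified in an auxiliary model at positive temperature. Let $H^{(p)}$, $p\ge1$, be independent centered Gaussian fields with covariance $NR(\sigma,\sigma')^p$, independent of $G$. For $\beta>0$ and $\alpha\ge0$, let $\langle\cdot\rangle$ be the average over independent replicas $\sigma^1,\sigma^2,\dots$ with weights $e^{\beta H^\alpha(\sigma)}/Z$, where $H^\alpha:=H+\alpha\sum_p2^{-p}H^{(p)}$. Write $R_{ab}:=R(\sigma^a,\sigma^b)$.

For $\alpha>0$ the model is generic, and the following holds under $\E\langle\cdot\rangle$ \cite[Chapter 2 and Section 3.7]{Pan}. The overlap array converges in law. In the limit, $R_{12}\ge\min(R_{13},R_{23})$, and the law of $R_{12}$ is the Parisi measure $\mu_{\beta,\alpha}$ on $[0,1]$. For continuous $g$, uniformly over $|\varphi|\le1$, we have the Ghirlanda--Guerra identity
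\begin{equation}\label{eq:gg}
2\,\E\langle\varphi(R_{12})g(R_{13})\rangle=\E\Big\langle\varphi(R_{12})\Big(g(R_{12})+\int g\,d\mu_{\beta,\alpha}\Big)\Big\rangle+o(1).
\end{equation}
Put $\gamma^{\beta,\alpha}(t):=\beta\mu_{\beta,\alpha}([0,t])$, and define $\kappa_k^{\beta,\alpha}$ from it as in \eqref{eq:kappa}. The Parisi functional is jointly continuous and has a unique minimizer \cite{AC1}, so $\mu_{\beta,\alpha}\to\mu_{\beta,0}$ as $\alpha\to0$. Also, $\gamma^{\beta,0}\to\gamma$ pointwise on $[0,1)$ as $\beta\to\infty$ \cite[proof of Theorem 2]{ACZ}.

\begin{lem}\label{lem:conc}
Let $\beta>0$, $\alpha\ge0$ and $n\in\{1,2\}$. Under $\E\langle\cdot\rangle$ conditioned on $\sigma^1,\dots,\sigma^n$, a $K$-Lipschitz function of $G$ deviates from its mean by more than $\delta$ with probability at most $2e^{-N\delta^2/(4K^2)}$.
\end{lem}

\begin{proof}
The conditional law of the disorder has density proportional to $Z^{-n}\prod_{a\le n}e^{\beta H^\alpha(\sigma^a)}$ with respect to its Gaussian law. This density is log-concave, since $\log Z$ is convex in the disorder. Such a tilt preserves the Gaussian concentration inequality \cite{Led}.
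\end{proof}

Let $\tilde U_k$ be a bounded Lipschitz function that equals $U_k$ on $[-3,3]$. The map $G\mapsto\tilde U_k(G)$ is Lipschitz for the Hilbert--Schmidt norm, uniformly in $N$, so the lemma applies to $(\sigma^1,\tilde U_k(G)\sigma^2)$. The model is invariant in law under signed permutations of the sites, and these act transitively on pairs with a given overlap. Hence the conditional mean of this quantity is a deterministic function of $R_{12}$.

\begin{lem}\label{lem:generic}
Let $\alpha>0$ and $F_k^{ab}:=(\sigma^a,U_k(G)\sigma^b)$. For every $k\ge0$ and $b\in\{1,2\}$,
$$
\E\big\langle|F_k^{1b}-\kappa_k^{\beta,\alpha}(R_{1b})|\big\rangle\to0 .
$$
\end{lem}

\begin{proof}
We omit the indices $\beta,\alpha$ and use induction on $k$. The case $k=0$ is trivial. The induction step is a form of the multiplication rule for Parisi matrices \cite{MP}.

By \eqref{eq:L}, integration by parts and \eqref{eq:algebra},
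$$
\E\langle F_{k+1}^{11}\rangle=\beta\,\E\langle F_k^{11}-R_{12}F_k^{12}\rangle+o(1)=\kappa_{k+1}(1)+o(1).
$$
With Lemma \ref{lem:conc}, this settles $b=1$. In the same way, uniformly over $|\varphi|\le1$,
$$
\E\langle\varphi(R_{12})F_{k+1}^{12}\rangle=\beta\,\E\big\langle\varphi(R_{12})\big(F_k^{12}+R_{12}F_k^{22}-2R_{13}F_k^{23}\big)\big\rangle+o(1).
$$
By the induction hypothesis, the last parenthesis can be replaced by
$$
\int_0^1\!\!\int_0^1\kappa_k'(v)\big(1_{\{R_{12}>v\}}+1_{\{R_{12}>t\}}-2\cdot1_{\{R_{13}>t,\,R_{23}>v\}}\big)\,dt\,dv .
$$
Suppose that $t,v$ are not atoms of $\mu$. If $t\le v$, ultrametricity lets us replace the last event by $\{R_{12}>t,R_{23}>v\}$. The case $t>v$ is symmetric. By \eqref{eq:gg}, the combination of indicators can then be replaced by $1_{\{R_{12}>t\wedge v\}}\,\mu([0,t\vee v])$. For $R_{12}=q\ge0$, the double integral multiplied by $\beta$ becomes
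$$
\int_0^q\Big(\kappa_k'(t)\chi(t)+\int_t^1\gamma\kappa_k'\Big)dt=\kappa_{k+1}(q).
$$
Thus $\E\langle\varphi(R_{12})(F^{12}_{k+1}-\kappa_{k+1}(R_{12}))\rangle\to0$ uniformly in $\varphi$. Since $F_{k+1}^{12}$ concentrates given $R_{12}$, the claim follows.
\end{proof}

We now return to the SK model. Let $\cN_\eps:=\{\sigma:H(\sigma)\ge\max H-\eps N\}$.

\begin{prop}\label{prop:rigid}
For every $k\ge0$ and $\delta>0$ there is $\eps>0$ such that, with overwhelming probability, all $\sigma,\sigma'\in\cN_\eps$ satisfy:
\begin{enumerate}
\item[(i)] $|(\sigma,U_k(G)\sigma')-\kappa_k(R(\sigma,\sigma'))|\le\delta$;
\item[(ii)] $|\one_S\,U_k(G)\sigma|\le\delta$ for every set $S$ of at most $\eps N$ sites;
\item[(iii)] $|(\one,\sigma)|\le\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\alpha=0$ and $\beta\ge2$. Since $\frac{\beta N}2\E\langle1-R_{12}^2\rangle=\E\langle H\rangle\le\E\max H\le N$, we have $\E\langle1-|R_{12}|\rangle\le2/\beta$. Given $\sigma^1$, the replica $\sigma^2$ is determined by a sign and by a set of $N(1-|R_{12}|)/2$ sites. By subadditivity of entropy and Jensen's inequality, the mean entropy of the Gibbs measure is at most $\log2+NJ(1/\beta)$. This entropy is at least $\log Z-\beta\max H$, which concentrates. So for every $\eta>0$ there are $\beta$ and $\eps$ such that, with overwhelming probability, every point of $\cN_\eps$ has Gibbs weight at least $e^{-\eta N}$.

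Markov's inequality now gives a transfer principle. Suppose that a property of one or two replicas fails with $\E\langle\cdot\rangle$-probability at most $2e^{-3\eta N}$ at this $\beta$. Then, with overwhelming probability, it holds throughout $\cN_\eps$. The rate in Lemma \ref{lem:conc} does not depend on $\beta$, so we may choose $\eta$ before $\beta$. By \eqref{eq:goe} we may also work with $\tilde U_k$ in place of $U_k$.

The law of $\sigma^1$ under $\E\langle\cdot\rangle$ is uniform, which gives (iii). For (ii), let $S$ have at most $rN$ elements. By symmetry of the sites, the conditional mean of $|\one_S\tilde U_k(G)\sigma^1|^2$ is at most $Cr$. Lemma \ref{lem:conc} and a union bound over at most $e^{NJ(r)}$ sets give (ii), once $r$ is small.

For (i), write $F(\sigma,\sigma'):=(\sigma,\tilde U_k(G)\sigma')$. The transfer principle gives $\eps_1>0$ and deterministic functions $f_N$ such that, with overwhelming probability,
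\begin{equation}\label{eq:fN}
|F(\sigma,\sigma')-f_N(R(\sigma,\sigma'))|\le\delta\qquad\text{for all }\sigma,\sigma'\in\cN_{\eps_1}.
\end{equation}
It remains to identify $f_N$. Choose $\beta_n\to\infty$ and positive $\alpha_n\to0$ such that $\gamma_n:=\gamma^{\beta_n,\alpha_n}\to\gamma$ pointwise on $(0,1)$. Lemma \ref{lem:generic} with $k=b=1$ and Lemma \ref{lem:parisi} give
$$
\int_0^1t\gamma_n(t)\,dt=\lim_N\frac1N\E\langle H\rangle\le e_0=\int_0^1t\gamma(t)\,dt .
$$
By the lemmas of Fatou and Scheff\'e and by monotonicity, $\gamma_n\to\gamma$ in $L^1$. Hence $\kappa_k^{\beta_n,\alpha_n}\to\kappa_k$ uniformly.

Divide $[0,1]$ into intervals of a small length $r$. Fix $n$ so large that three things hold: $\kappa_k^{\beta_n,\alpha_n}$ is within $\delta$ of $\kappa_k$; the measure $\mu_{\beta_n,\alpha_n}$ charges the interior of every interval; and the replicas of this model belong to $\cN_{\eps_1}$ with probability tending to one. The second is possible because $\gamma$ is strictly increasing. The third is possible because, with overwhelming probability, $\max|H^\alpha-H|\le C\alpha N$ and $H^\alpha(\sigma^1)\ge\max H^\alpha-2N/\beta$. Now compare Lemma \ref{lem:generic} with \eqref{eq:fN} for these replicas. For large $N$, every interval contains an attainable overlap $q$ with $|f_N(q)-\kappa_k(q)|\le3\delta$.

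Let $\sigma,\sigma'\in\cN_{\eps_1/2}$. Changing the sign of $\sigma'$ if needed, assume that their overlap is nonnegative. Flipping at most $rN/2$ spins of $\sigma'$ makes the overlap equal to such a $q$. When $\|G\|\le3$, this changes $H(\sigma')/N$ and $F$ by at most $C\sqrt r$. For small $r$ the new configuration lies in $\cN_{\eps_1}$, and \eqref{eq:fN} gives (i) with $5\delta$ in place of $\delta$.
\end{proof}

We can now turn to ties. Write $\Ex_xf$ for the expectation of $f(G,\sigma)$ when $\sigma\in\Sigma_N^+$ is the ground state of $H_x$. For distinct $\sigma,\sigma'\in\Sigma_N^+$, the difference $D:=H_x(\sigma)-H_x(\sigma')$ is a nondegenerate Gaussian variable. Let $p_D$ be its density. The {\it tie measure} $\nu_x$ on triples $(G,\sigma,\sigma')$ is defined by
$$
\int g\,d\nu_x:=\sum_{\sigma\ne\sigma'\in\Sigma_N^+}p_D(0)\,\E\big[g(G,\sigma,\sigma')\,1_{\{\sigma\text{ maximizes }H_x\}}\,\big|\,D=0\big].
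$$
It is symmetric in $\sigma$ and $\sigma'$. Under $\nu_x$ we write $R:=R(\sigma,\sigma')$.

The matrices $G$ for which $\sigma$ is a ground state form a polyhedron, bounded by the pairwise nonparallel hyperplanes $\{D=0\}$. We apply the divergence theorem on each polyhedron and sum over $\sigma$. For vectors $v,w$ that depend on $\sigma$ and polynomially on $G$, this gives
\begin{equation}\label{eq:div}
\Ex_x\big[\cL(v\odot w)\big]=\int\big((v,\sigma)(w,\sigma)-(v,\sigma')(w,\sigma')\big)\,d\nu_x .
\end{equation}
In particular, $\int(1-R^2)\,d\nu_x=\Ex_x(\sigma,G\sigma)\le C$ for all $x$ and $N$.

\begin{lem}\label{lem:bad}
Let $\mathcal B$ be a set of matrices whose $1/N$-neighborhood in operator norm has probability at most $e^{-cN}$. Then, for every $k$, the integral $\int(1+\|G\|)^k1_{\mathcal B}(G)\,d\nu_x$ is exponentially small, uniformly in $x$.
\end{lem}

\begin{proof}
For $G$ on the face $(\sigma,\sigma')$ and $0<t\le1$, put $G_t:=G+t\sigma\sigma^T/N^2$. Then $\|G_t-G\|\le1/N$. All the differences that define the polyhedron of $\sigma$ increase strictly with $t$. So $G_t$ determines $\sigma$, $G$ and $t$, and outside a null set it determines $\sigma'$. We have $\partial_tD=(1-R^2)/2\ge1/(2N)$, and the Gaussian density at $G$ is at most $e^{1+\|G_t\|}$ times the density at $G_t$. After the change of variables $(G,t)\mapsto G_t$, the integral is at most $CN$ times the expectation of $(2+\|G\|)^ke^{\|G\|}$ over the neighborhood of $\mathcal B$. We conclude by the Cauchy--Schwarz inequality.
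\end{proof}

For bounded $x$ and large $N$, every maximizer of $H_x$ lies in $\cN_\eps$. A perturbation of $G$ of norm $1/N$ affects \eqref{eq:goe} and Proposition \ref{prop:rigid} only through a small change of $\delta$ and $\eps$. So we may use both under $\Ex_x$ and under $\nu_x$, up to exponentially small errors.

\begin{prop}\label{prop:ties}
Fix $x\ge0$, and let $f=f_N:\Sigma_N^+\to[1,N+1]$. The image under $|R|$ of the measure $f(\sigma)(1-R^2)\,\nu_x/\Ex_xf$ converges weakly on $[0,1]$ to $(1-q^2)\,d\gamma(q)$. In particular, no mass accumulates at $q=1$.
\end{prop}

\begin{proof}
By \eqref{eq:div} with $v=f\sigma$ and $w=\sigma$, the total mass is $\Ex_x[f\,(\sigma,G\sigma)]/\Ex_xf$. It tends to $\kappa_1(1)$, which equals $\int(1-q^2)\,d\gamma$ by \eqref{eq:algebra}. Let $\mu$ be a subsequential limit.

For a polynomial $P=\sum_ka_kU_k$, put
$$
w:=P(G)\sigma-(\sigma,P(G)\sigma)\,\sigma,\qquad \omega(q):=\sum_ka_k\big(\kappa_k(q)-q\kappa_k(1)\big).
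$$
Note that $(w,\sigma)=0$. Differentiating the coefficient $(\sigma,P(G)\sigma)$ contributes $O(1/N)$ to $\cL(w\odot w)$ when $\|G\|\le3$. Since $\kappa_0(q)=q$, we can write $\omega=\sum_kb_k\kappa_k$. By \eqref{eq:L}, Proposition \ref{prop:rigid}(i) and \eqref{eq:algebra}, the quantity $\cL(w\odot w)$ is arbitrarily close, with overwhelming probability, to
$$
\sum_{j,k}b_jb_k\kappa_{j+k+1}(1)=-\int\omega^2\,d\gamma .
$$
Therefore \eqref{eq:div} with $v=fw$ gives
$$
\frac1{\Ex_xf}\int f(\sigma)\,(w,\sigma')^2\,d\nu_x\to\int\omega^2\,d\gamma .
$$

On $\{|R|\le1-r\}$ we can replace $(w,\sigma')$ by $\omega(R)$, by Proposition \ref{prop:rigid}(i). On $\{|R|>1-r\}$, let $S$ be the set where $\sigma'$ differs from $\sgn(R)\sigma$. It has at most $rN/2$ elements, and
$$
(w,\sigma')^2=(w,\sigma'-\sgn(R)\sigma)^2\le2(1-R^2)\,|\one_Sw|^2 .
$$
By Proposition \ref{prop:rigid}(ii), this region contributes arbitrarily little when $r$ is small. We obtain
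\begin{equation}\label{eq:omega}
\int_{(0,1)}\frac{\omega(q)^2}{1-q^2}\,d\mu(q)=\int\omega^2\,d\gamma .
\end{equation}

The function $\chi$ is continuous and strictly decreasing, so polynomials in $\chi$ are dense in $C[0,1]$. The functions $\omega$ are therefore dense, for the $C^1$ norm, among $C^1$ functions that vanish at $0$ and $1$. Identity \eqref{eq:omega} extends to all these functions, so $\mu=(1-q^2)\,d\gamma$ on $(0,1)$. The total masses agree and $\gamma(0)=0$. Hence $\mu$ has no atom at $0$ or $1$.
\end{proof}

By subtraction, the proposition can also be used with weights $0\le f\le N$ such that $\Ex_xf$ is bounded, with an additive error $o(1)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Under $\nu_x$, we write $m:=m(\sigma)$, $m':=m(\sigma')$ and
$$
\Delta:=m-m',\qquad y:=\Delta/2,\qquad u:=(m+m')/2 .
$$
The field at which the lines of $\sigma$ and $\sigma'$ cross has density $|\Delta|\,p_D(0)$ at $x$. Each pair is counted twice in $\nu_x$. Hence, for $\phi\ge0$,
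\begin{equation}\label{eq:rice}
\E\sum_{x_j\le L}\phi(Q_j,\Delta_j)=\frac12\int_0^L\!\!\int|\Delta|\,\phi(R,|\Delta|)\,d\nu_x\,dx .
\end{equation}
We need the law of $\Delta$ and the sign of $R$ under $\nu_x$. Until the final step, $L\ge1$ and $x\in(0,L]$ are fixed, and $h=x/\sqrt N$. We begin with the lower bound on the susceptibility.

\begin{lem}\label{lem:susc}
We have $\liminf_N\Ex_xm\ge x$.
\end{lem}

\begin{proof}
For $\sigma\in\Sigma_N$, let $\pi(\sigma)$ be the probability that $\sigma$ maximizes $H_x$. For $\sigma\in\Sigma_N^+$ and $b\in\R^N$, let
$$
\pi_\sigma(b):=\prob\big(H(\sigma)+b\cdot\sigma\ge H(\sigma')+b\cdot\sigma'\text{ for all }\sigma'\in\Sigma_N^+\big).
$$
This function is positive and differentiable, and it is log-concave by Pr\'ekopa's theorem \cite{Pre}. At $b=h\one$ it equals $\pi(\sigma)$. Its derivative in $b_i$ there is the integral of $\sigma_i-\sigma_i'$ over the part of $\nu_x$ with first configuration $\sigma$. Let $a(\sigma)\ge0$ be the average of $\partial_i\log\pi_\sigma(h\one)$ over the sites with $\sigma_i=1$.

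For such a site, let $\sigma^{(i)}$ be $\sigma$ with the spin $i$ flipped. Changing the sign of row and column $i$ of $G$, and then using log-concavity, we get
$$
\pi(\sigma^{(i)})\le\pi_\sigma(h\one-2h\one_{\{i\}})\le\pi(\sigma)\exp\big(-2h\,\partial_i\log\pi_\sigma(h\one)\big).
$$
The left side is the same for all these sites. Hence $\pi(\sigma^{(i)})\le\pi(\sigma)e^{-2ha(\sigma)}$.

For $f:\Sigma_N^+\to[0,1]$,
$$
\Ex_x[fa]=\int f(\sigma)\,\frac{1-R+(\one,\sigma)-(\one,\sigma')}{1+(\one,\sigma)}\,d\nu_x .
$$
The integrand is nonnegative. Restrict the integral to $|R|\le1-r$, apply Propositions \ref{prop:rigid}(iii) and \ref{prop:ties}, and let $r\to0$. Since $\int(1-q)\,d\gamma=\chi(0)=1$, we get $\Ex_x[fa]\ge\Ex_xf-o(1)$. The choice $f=1_{\{a\le1-\delta\}}$ shows that $a>1-\delta$ at the ground state with probability tending to one.

Let $n_\pm(\sigma)$ be the number of spins equal to $\pm1$. Flipping a minus spin keeps a configuration in $\Sigma_N^+$, so
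$$
\Ex_xn_-\le\sum_{\sigma\in\Sigma_N^+}\ \sum_{i:\sigma_i=1}\pi(\sigma^{(i)})\le\Ex_x\big[n_+e^{-2ha}\big].
$$
Since $n_+\ge N/2$, we conclude that $\Ex_xm\ge\frac{\sqrt N}2\,\Ex_x[1-e^{-2ha}]\ge(1-\delta)x-o(1)$.
\end{proof}

The next step is to move the magnetizations from the configurations into the field. Let $\cK$ be the set of matrices such that $\|G\|\le3$ and $v\cdot Gv\le v\cdot v/(16L)$ for all $v\in\{-1,0,1\}^N$ with at most $r_1N$ nonzero entries. This set is convex and invariant under signed permutations. Each ratio $v\cdot Gv/v\cdot v$ is Gaussian with variance $2/N$. By a union bound and Lemma \ref{lem:bad}, we can fix $r_1=r_1(L)\in(0,1)$ so that $\nu_x(G\notin\cK)$ is exponentially small.

For a nonempty proper subset $S$ of the sites, let $T$ be its complement, and put
$$
\sigma^S:=\one_T-\one_S,\qquad t_S:=\#T/N,\qquad R_S:=2t_S-1 .
$$
For $b\in\R^N$, put $D:=H(\one)-H(\sigma^S)+b\cdot(\one-\sigma^S)$ and
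$$
F_S(b):=p_D(0)\,\prob\big(G\in\cK,\ \one\text{ maximizes }H(\sigma)+b\cdot\sigma\text{ over }\Sigma_N\,\big|\,D=0\big).
$$
Let $F_S^0$ be the same quantity for $b=0$ and without the restriction to $\cK$. The function $F_S$ has three properties.
\begin{enumerate}
\item[(F1)] It is log-concave. Indeed, solve $D=0$ for one Gaussian coordinate and apply Pr\'ekopa's theorem.
\item[(F2)] It is invariant under permutations within $S$ and within $T$. It is also invariant under $b\mapsto b\sigma^S$, because the gauge transformation by $\sigma^S$ exchanges $\one$ and $\sigma^S$.
\item[(F3)] It is nondecreasing in $b_i$ for $i\in T$. Raising such a coordinate leaves $D$ unchanged and relaxes the constraints.
\end{enumerate}

Let $\zeta$ be uniform on $\Sigma_N$. The pair $(\sigma,\sigma')=(\zeta,\zeta\sigma^S)$ has
$$
y=\frac1{\sqrt N}\sum_{i\in S}\zeta_i,\qquad u=\frac1{\sqrt N}\sum_{i\in T}\zeta_i,
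$$
and these two variables are independent. By (F2), $F_S(h\zeta)$ is a function $F_S[y,u]$ that is even in $y$. It vanishes unless $|y|\le u$, because maximizers have nonnegative magnetization. The gauge transformation by $\zeta$ gives, for $g\ge0$,
\begin{equation}\label{eq:gauge}
\int g(R,y,u)1_{\cK}(G)\,d\nu_x=\sum_S\E\big[g(R_S,y,u)\,2^NF_S[y,u]\,1_{\{\zeta,\zeta\sigma^S\in\Sigma_N^+\}}\big].
\end{equation}
The indicator on the right equals one when $|y|<u$. From now on we absorb the factor $2^N$ into $F_S$ and $F_S^0$. Proposition \ref{prop:ties} at zero field then reads
\begin{equation}\label{eq:F0}
\sum_S(1-R_S^2)F_S^0\,\delta_{|R_S|}\to4(1-q^2)\,d\gamma(q).
\end{equation}

\begin{lem}\label{lem:crude}
For large $N$, uniformly in $x\in(0,L]$, we have $F_S[y,u]\le F_S^0\,e^{4xu/t_S}$. If $t_S\le r_1$, we also have $F_S[y,u]\le F_S^0\,e^{u/(8t_S)}$.
\end{lem}

\begin{proof}
We may assume $u\ge0$. Averaging over the symmetries (F2) and using (F1), we get $F_S[y,u]\le F_S(\lambda\one_T)$, where $\lambda:=xu/(Nt_S)\le h$.

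Let $G$ belong to the set that defines $F_S(\lambda\one_T)$. Put $n:=\#T$ and $G':=G+(2\lambda/n)\one_T\one_T^T$. The constraints for $\sigma$ and for $-\sigma$ together give
$$
H(\sigma)-H(\one)\le\lambda\big(n-|\one_T\cdot\sigma|\big)\le\frac\lambda n\big(n^2-(\one_T\cdot\sigma)^2\big).
$$
So $\one$ is a zero-field ground state for $G'$, and it is still tied with $\sigma^S$. The map $G\mapsto G'$ is thus a translation inside the hyperplane $\{D=0\}$, with image in the set that defines $F_S^0$. The ratio of the Gaussian densities at $G$ and at $G'$ is
$$
\exp\Big(N\lambda\Big(\frac{\one_T\cdot G\one_T}{n}+\lambda\Big)\Big).
$$
Both bounds now follow from the definition of $\cK$.
\end{proof}

We record some consequences, using \eqref{eq:F0} and the bound $\prob(u\ge v)\le e^{-v^2/(2t_S)}$ for $v\ge0$. On $\{|R|\le1-r\}$, all moments of $u$ and $y$ under $\nu_x$ are bounded in $N$. On the same set, the indicator in \eqref{eq:gauge} can be dropped at a cost $o(1)$ for bounded $g$, since $\prob(|y|=u)\to0$. Proposition \ref{prop:ties} with $f=1+m^2$ then shows that $\Ex_xm^2$ is bounded in $N$.

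Next we consider overlaps close to $\pm1$. If $R_S\ge0$, then $\E[\Delta^2e^{8xu}]\le C_L(1-R_S)$. If $t_S\le r_1$, we use $\Delta^2\le4u^2$ and
$$
\E\big[u^2e^{u/(8t_S)};\,u\ge1\big]\le\sum_{j\ge1}(j+1)^2e^{-j^2/(4t_S)}\le Ct_S .
$$
Together with \eqref{eq:F0}, these bounds give
\begin{equation}\label{eq:ends}
\lim_{r\to0}\limsup_{N\to\infty}\int\Delta^2\big(1_{\{R>1-r\}}+1_{\{R<-1+r,\ u\ge1\}}\big)\,d\nu_x=0 .
\end{equation}
They also show that the integral of $\Delta^2$ over $\{R\ge0\}\cup\{u\ge1\}$ is bounded uniformly in large $N$ and in $x\in(0,L]$.

We come to the main comparison. For a function $\varphi$ on $[0,\infty)$ and a standard Gaussian $\xi$, put $\bar\varphi(q):=\E\,\varphi(\sqrt{2(1-q)}\,|\xi|)$.

\begin{prop}\label{prop:dom}
Let $\varphi$ be continuous and nondecreasing, with $0\le\varphi(s)\le Cs^2$. Let $g(R,u)\in[0,1]$ be measurable, and suppose that it vanishes for $R$ in a neighborhood of $-1$. Then
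$$
\limsup_{N\to\infty}\int g(R,u)\big(\varphi(|\Delta|)-\bar\varphi(R)\big)\,d\nu_x\le0 .
$$
\end{prop}

\begin{proof}
By \eqref{eq:ends}, we may assume that $g$ is supported in $\{|R|\le1-r\}$. All sums below are over the sets $S$ with $|R_S|\le1-r$. We show that $F_S[y,u]$ is close to a nonincreasing function of $|y|$.

Fix $K>0$. For real $y,u$, let
$$
F_S^*[y,u]:=\max\big\{F_S[y',u']:\ |y|\le|y'|\le K,\ 0\le u'\le u\wedge K\big\}.
$$
The maximum is over attainable values, and $\max\emptyset=0$. This function is nonincreasing in $|y|$ and nondecreasing in $u$. By Lemma \ref{lem:crude} it is at most $C_KF_S^0$. It dominates $F_S$ on $\{u\le K\}$.

Fix $p\in(0,1/2)$. We claim that for large $N$, on the event $\{|y|,|u|\le N^{1/4}\}$,
\begin{equation}\label{eq:hull}
F_S^*[y,(1-p)u]\le F_S\big((1-p)h\zeta\big).
\end{equation}
Let $(y',u')$ be admissible in the maximum on the left. Choose constants $c_\pm$ and $c$ so that the vectors
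$$
v^\pm:=(1-p)\zeta+c_\pm\one_S+c\one_T
$$
have sum $\pm\sqrt N\,|y'|$ over $S$ and sum $\sqrt N\,u'$ over $T$. Then $c_-\le0\le c_+$ and $c\le0$. These constants are $O(N^{-1/4})$, so $v^\pm\in[-1,1]^N$. A point of a cube whose coordinate sum is attained by a vertex is a convex combination of vertices with that sum. We apply this on $S$ and on $T$. By (F1) and (F2), we get $F_S(hv^\pm)\ge F_S[y',u']$. The vector $(1-p)\zeta+c\one_T$ is a convex combination of $v^+$ and $v^-$. So (F1) and (F3) give \eqref{eq:hull}.

By the Berry--Esseen theorem, the Kolmogorov distance between $u$ and $(1-p)u$ is at most $Cp+o(1)$, uniformly in $S$. Since $F_S^*$ is bounded and monotone in $u$, \eqref{eq:hull} yields
$$
\E F_S^*[y,u]\le\E F_S\big((1-p)h\zeta\big)+C_K\big(p+o(1)\big)F_S^0 .
$$
Now we use that the limit in Proposition \ref{prop:ties} does not depend on the field. By \eqref{eq:gauge} at $x$ and at $(1-p)x$, both $\sum_S\E F_S(h\zeta)$ and $\sum_S\E F_S((1-p)h\zeta)$ converge to $\gamma(1-r)$. Letting $p\to0$, we get
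$$
\limsup_{N\to\infty}\sum_S\E\big[F_S^*-F_S\big]\le0 .
$$
By Lemma \ref{lem:crude}, $\sum_S\E[(1+\Delta^2)F_S;\,u>K]\le\eta_K$ for large $N$, where $\eta_K\to0$ as $K\to\infty$. Therefore $\sum_S\E(F_S^*-F_S)_+\le\eta_K+o(1)$.

Given $u$, the functions $\varphi(2|y|)$ and $F_S^*$ are monotone in $|y|$ in opposite directions. Chebyshev's association inequality gives
$$
\sum_S\E\big[g\,\varphi(2|y|)F_S\big]\le\sum_S\E\big[g\,\varphi(2|y|)F_S^*\big]+C\eta_K\le\sum_S\E\big[\varphi(2|y|)\big]\,\E\big[gF_S^*\big]+C\eta_K .
$$
By the central limit theorem, $\E\varphi(2|y|)=\bar\varphi(R_S)+o(1)$ uniformly in $S$. Replacing $F_S^*$ by $F_S$ on the right costs at most $C\eta_K+o(1)$. We conclude by \eqref{eq:gauge}, letting $K\to\infty$.
\end{proof}

The last ingredient controls negative overlaps. Put $\psi(q):=2q-\kappa_1(q)$. For $q\ge0$ this equals $2\int_0^q(1-\chi)$, so $\psi$ is positive and increasing on $(0,1]$. By Lemma \ref{lem:parisi},
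\begin{equation}\label{eq:psi}
\int\big(\psi(1)-\psi\big)\,d\gamma=2\int_0^1\gamma\,(1-\chi)=2\chi(0)-\chi(0)^2=1 .
\end{equation}

\begin{lem}\label{lem:sign}
For every $r>0$,
$$
\limsup_{N\to\infty}\int_{\{-1+r\le R<0\}}\psi(|R|)\,u^2\,d\nu_x\le\frac12 .
$$
\end{lem}

\begin{proof}
Let $\mathbf e:=\sqrt N\,\one$, so that $m=(\mathbf e,\sigma)$. Put $Y:=(\mathbf e,G\sigma)$ and $Y':=(\mathbf e,G\sigma')$. We apply \eqref{eq:div} to the four fields $m\,\mathbf e\odot\sigma$, $m\,\mathbf e\odot G\sigma$, $m\,G\mathbf e\odot\sigma$ and $Y\mathbf e\odot\sigma$. With $B:=(\mathbf e,G^2\sigma)-(1+1/N)m$, this gives the exact identities
\begin{align*}
\Ex_x[mY]&=\int\big(m^2-Rmm'\big)\,d\nu_x,\\
\Ex_x[mB]&=\int\big(m^2(\sigma,G\sigma)-mm'(\sigma',G\sigma)\big)\,d\nu_x,\\
\Ex_x[mB]&=\int\big(mY-RmY'\big)\,d\nu_x,\\
\Ex_x\big[Y^2-1-m^2/N\big]&=\int\big(mY-Rm'Y\big)\,d\nu_x .
\end{align*}
The last two integrals are equal, by the symmetry of $\nu_x$. Put $z:=m\sigma-m'\sigma'$ and let $\lambda>2$. Using the symmetry again,
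\begin{equation}\label{eq:psd}
\frac12\int\big(z,(\lambda-G)z\big)\,d\nu_x=\Ex_x\Big[\lambda mY-Y^2+1+\frac{m^2}N\Big]\le1+\Big(\frac{\lambda^2}4+\frac1N\Big)\Ex_xm^2 .
\end{equation}

By \eqref{eq:goe}, the integrand on the left is nonnegative outside a negligible set. We may therefore restrict the integral to $\{|R|\le1-r'\}$, for any $r'\in(0,r)$. There, Proposition \ref{prop:rigid}(i) gives
\begin{multline*}
\frac12\big(z,(\lambda-G)z\big)\ge\frac12\big(z,(2-G)z\big)\\
=\frac{m^2+m'^2}2\big(\psi(1)-\psi(|R|)+o(1)\big)+\frac{\psi(|R|)}2\big(m-\sgn(R)m'\big)^2 .
\end{multline*}
By Proposition \ref{prop:ties}, the first term integrates to $\Ex_xm^2\int_0^{1-r'}(\psi(1)-\psi)\,d\gamma+o(1)$. Recall that $\Ex_xm^2$ is bounded. By \eqref{eq:psi}, this term cancels the last term of \eqref{eq:psd} as $r'\to0$ and $\lambda\to2$. The second term is nonnegative, and it equals $2\psi(|R|)u^2$ when $R<0$.
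\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Pi:=L^{-1}\,\E\sum_{x_j\le L}\Delta_j\,\delta_{(Q_j,\Delta_j)}$. By \eqref{eq:rice},
\begin{equation}\label{eq:Pi}
\int\phi\,d\Pi=\frac1{2L}\int_0^L\!\!\int\Delta^2\phi(R,|\Delta|)\,d\nu_x\,dx .
\end{equation}
We write $o_*(1)$ for a quantity that vanishes in the double limit of the theorem. The uniform bounds stated after \eqref{eq:div} and \eqref{eq:ends} allow us to integrate in $x$ the estimates proved for fixed $x$.

At zero field the ground state is uniform on $\Sigma_N^+$, so $\Ex_0m\le1$. By Lemma \ref{lem:susc}, the total mass of $\Pi$ is
\begin{equation}\label{eq:mass}
\frac{\Ex_Lm-\Ex_0m}L\ge1-o_*(1).
\end{equation}

We first show that $\Pi(q<0)=o_*(1)$. An avalanche with $u<\sqrt L$ ends at a magnetization below $2\sqrt L$. The magnetization is nonnegative and nondecreasing in $x$, so the sizes of these avalanches add up to at most $2\sqrt L$. They contribute at most $2/\sqrt L$ to $\Pi$. For the other avalanches, use \eqref{eq:ends} and Proposition \ref{prop:dom} with $\varphi(s)=s^2$, for which $\bar\varphi\le4$. Then split at $R=-r_0$, and apply Proposition \ref{prop:ties} and Lemma \ref{lem:sign} to the two parts. For every $r_0\in(0,1)$ this gives
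$$
\limsup_{N\to\infty}\int_{\{R<0,\ u\ge\sqrt L\}}\Delta^2\,d\nu_x\le4\gamma(r_0)+\frac2{\psi(r_0)L}.
$$
We let $L\to\infty$ and then $r_0\to0$ to get the claim.

Next we show that the comparison in Proposition \ref{prop:dom} is an equality on average. Put
$$
d(x):=\int_{\{R\ge0\}}\big(2(1-R)-\Delta^2\big)\,d\nu_x,\qquad d'(x):=\int_{\{R<0\}}2(1-|R|)\,d\nu_x .
$$
We have $d'(x)\ge0$, and $d(x)\ge-o(1)$ by Proposition \ref{prop:dom}. Proposition \ref{prop:ties} gives $\int(1-|R|)\,d\nu_x\to\chi(0)=1$. Therefore
$$
\frac1{2L}\int_0^L\big(d(x)+d'(x)\big)\,dx=1-\Pi(q\ge0)+o(1).
$$
By \eqref{eq:mass} and the previous step, the right side is at most $o_*(1)$. Hence the total mass of $\Pi$ is $1+o_*(1)$, and
\begin{equation}\label{eq:deficit}
\frac1L\int_0^L\big(|d(x)|+d'(x)\big)\,dx=o_*(1).
\end{equation}

Finally, let $g:[0,1]\to[0,1]$ be continuous, and let $\varphi$ be a $C^1$ function with compact support in $(0,\infty)$. Choose $C$ so that both functions $Cs^2\pm\varphi(s)$ are nondecreasing. Apply Proposition \ref{prop:dom} to them with the weight $g(R)1_{\{R\ge0\}}$, and to $s^2$ with the weight $(1-g(R))1_{\{R\ge0\}}$. This gives
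$$
\Big|\int_{\{R\ge0\}}g(R)\big(\varphi(|\Delta|)-\bar\varphi(R)\big)\,d\nu_x\Big|\le C\,d(x)+o(1).
$$
The function $\bar\varphi(q)/(1-q)$ extends continuously to $[0,1]$. So, by Proposition \ref{prop:ties},
$$
\int_{\{R\ge0\}}g(R)\bar\varphi(R)\,d\nu_x=\int g\bar\varphi\,d\gamma+O(d'(x))+o(1).
$$
With \eqref{eq:Pi} and \eqref{eq:deficit}, we obtain
$$
\int_{\{q\ge0\}}g(q)\frac{\varphi(s)}{s^2}\,d\Pi=\frac12\int g\bar\varphi\,d\gamma+o_*(1)=\int g(q)\frac{\varphi(s)}{s^2}\,s\,\rho(dq,ds)+o_*(1).
$$
Thus $\Pi$ converges vaguely on $[-1,1]\times(0,\infty)$ to the probability measure $s\rho(dq,ds)$. Its total mass tends to one, so the convergence is weak.
\end{proof}

\section{The exponent and the number of avalanches}

The behavior of $\rho$ at zero is governed by the divergence of $\gamma$ at one. Lemma \ref{lem:parisi} bounds this divergence from above, and we first prove a bound from below.

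\begin{lem}\label{lem:lower}
There is $c>0$ such that $\chi(1-a)\ge c\sqrt a$ for $0<a\le1$.
\end{lem}

\begin{proof}
Let $t=1-a$. We may assume that $\chi(t)\le\sqrt a/4$. The drift of $X$ over $[t,1]$ is then at most $\sqrt a/4$ in absolute value. Condition on the past up to time $t$. By symmetry, suppose that $v:=X_t/\sqrt a\ge0$. Put $\xi:=(W_t-W_1)/\sqrt a$ and $\mathcal E:=\{M_1=-1\}$. Then
$$
\{\xi>v+1/4\}\subset\mathcal E\subset\{\xi\ge v-1/4\}.
$$
If $v\ge1$, then $\E[\xi;\mathcal E]\ge\frac34\prob(\mathcal E)$. If $v<1$, then
$$
\E[\xi;\mathcal E]\ge\E[\xi;\,\xi>5/4]-\E[|\xi|;\,-1/4\le\xi<0]>0 .
$$
In both cases $\E[\xi;\mathcal E]\ge c\,\prob(\mathcal E)\ge c(1-M_t^2)/4$. The conditional mean of $(M_1-M_t)(W_1-W_t)$ is $2\sqrt a\,\E[\xi;\mathcal E]$. Removing the conditioning and using \eqref{eq:cov}, we get $a\chi(t)\ge\int_t^1\chi\ge c'a^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
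Write $\ell(a):=\log(e/a)$. Since $\gamma$ is increasing, for $1\le K\le1/a$ we have
$$
\frac{\chi(1-Ka)-\chi(1-a)}{Ka}\le\gamma(1-a)\le\frac{\chi(1-a)}a .
$$
Take $K$ equal to a large multiple of $\ell(a)$. Lemmas \ref{lem:parisi} and \ref{lem:lower} give
\begin{equation}\label{eq:gamma}
\frac c{\sqrt{a\,\ell(a)}}\le\gamma(1-a)\le C\sqrt{\frac{\ell(a)}a},
\end{equation}
where the upper bound holds for all $a\le1$ and the lower bound for small $a$.

For the upper bound on $\rho(s)$, split the integral in \eqref{eq:rho} over the sets $\{4^js^2\le1-q<4^{j+1}s^2\}$, $j\in\mathbb Z$. On such a set the integrand is at most $2^{-j}\exp(-4^{-j-2})$. By \eqref{eq:gamma}, the mass of the set is at most $C2^{-j}s^{-1}\sqrt{\ell(s^2)+2|j|}$. The sum over $j$ is at most $Cs^{-1}\sqrt{\ell(s^2)}$.

For the lower bound, let $K$ be a large multiple of $\ell(s^2)^2$. By \eqref{eq:gamma}, for small $s$ the set $\{s^2\le1-q\le Ks^2\}$ has mass at least $c\,s^{-1}\ell(s^2)^{-1/2}$. On this set the integrand is at least $c/\sqrt K$. This proves the bound for small $s$. It extends to $s\le1/2$ because $\rho$ is continuous and positive.
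\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The functions $s^{-1}1_{\{s\ge s_0\}}$ and $s^{-1}1_{\{s\ge s_0,\,|q|\le q_0\}}$ are bounded and continuous $\rho$-almost everywhere, so Theorem \ref{thm:main} applies to them. The first function gives the first assertion.

By \eqref{eq:rice}, the mean number of avalanches with $x_j\le L$, $|Q_j|\le q_0$ and $\Delta_j<s_0$ is at most
$$
\frac{s_0}2\int_0^L\nu_x(|R|\le q_0)\,dx\le\frac{Cs_0L}{1-q_0^2}.
$$
We can therefore let $s_0\to0$ for the second function. Integrating $\rho(dq,ds)$ over $s>0$ gives $\sqrt{(1-q)/\pi}\,d\gamma(q)$, which is the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGZ} G. W. Anderson, A. Guionnet, O. Zeitouni, {\it An Introduction to Random Matrices}, Cambridge University Press (2010).

\bibitem{AL} P. M. Aronow, P. Lopatto, {\it Overlap structure of mixed even $p$-spin models}, arXiv:2609.17442.

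\bibitem{AC1} A. Auffinger, W.-K. Chen, {\it The Parisi formula has a unique minimizer}, Comm. Math. Phys. 335 (2015).

\bibitem{AC2} A. Auffinger, W.-K. Chen, {\it Parisi formula for the ground state energy in the mixed $p$-spin model}, Ann. Probab. 45 (2017).

\bibitem{ACZ} A. Auffinger, W.-K. Chen, Q. Zeng, {\it The SK model is infinite step replica symmetry breaking at zero temperature}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{BM} J. Boursier, J.-C. Mourrat, {\it Free energy of non-convex multi-species Ising spin glasses with external fields}, arXiv:2610.18350.

\bibitem{Chen} H.-B. Chen, {\it FRSB in the SK spin glass: convergence to full-interval support at zero temperature}, arXiv:2607.18032.

\bibitem{CHI} H.-B. Chen, F.-H. Ho, V. Issa, {\it Free energy of non-convex vector spin glasses}, arXiv:2610.18744.

\bibitem{CHL} W.-K. Chen, M. Handschy, G. Lerman, {\it On the energy landscape of the mixed even $p$-spin model}, Probab. Theory Related Fields 171 (2018).

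\bibitem{LMW1} P. Le Doussal, M. M\"uller, K. J. Wiese, {\it Avalanches in mean-field models and the Barkhausen noise in spin-glasses}, EPL 91 (2010), arXiv:1007.2069.

\bibitem{LMW2} P. Le Doussal, M. M\"uller, K. J. Wiese, {\it Equilibrium avalanches in spin glasses}, Phys. Rev. B 85 (2012), arXiv:1110.2011.

\bibitem{Led} M. Ledoux, {\it The Concentration of Measure Phenomenon}, American Mathematical Society (2001).

\bibitem{Lop} P. Lopatto, {\it Full replica symmetry breaking in the Sherrington--Kirkpatrick model}, arXiv:2607.11756.

\bibitem{MP} M. M\'ezard, G. Parisi, {\it Replica field theory for random manifolds}, J. Physique I 1 (1991).

\bibitem{Pan} D. Panchenko, {\it The Sherrington--Kirkpatrick Model}, Springer (2013).

\bibitem{Pre} A. Pr\'ekopa, {\it On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem{Dyson} {\it Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field}, preprint, arXiv:2612.47081.

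\bibitem{YR} H. Yoshino, T. Rizzo, {\it Stepwise responses in mesoscopic glassy systems: a mean-field approach}, Phys. Rev. B 77 (2008).

\bibitem{YK} A. P. Young, S. Kirkpatrick, {\it Low-temperature behavior of the infinite-range Ising spin-glass: exact statistical mechanics for small samples}, Phys. Rev. B 25 (1982).

\end{thebibliography}

\end{document}
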